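# Longest increasing subsequences of random walks and the maximal drawup of Brownian motion – the limit law and its applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the length $L_n$ of the longest increasing subsequence of a centred random walk whose steps have all moments finite. To leading order, $L_n$ is a deterministic multiple of the maximal drawup of the walk. Consequently $L_n/\mathbf EL_n$ converges in law to $\sqrt{2/\pi}\,\max_{t\le1}|B_t|$, where $B$ is a standard Brownian motion. This holds both for integer steps and for steps with a bounded density, and it identifies the universal scaling function observed numerically by Mendonça.

We also calculate the leading constants in terms of an ordinary differential equation and the ground state energy of a curve in a Brownian potential.

As applications we obtain convergence of moment-generating functions and the exact asymptotics of the mean and the variance. We also show that upward truncated variation is the scaling limit of a subsequence problem with commission.

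## 1. Introduction

Let $S_n=X_1+\dots+X_n$ be a random walk with i.i.d. steps of mean zero and variance $\sigma^2>0$, having all moments finite. Let $L_n$ be the length of the longest nondecreasing subsequence of $S_1,\dots,S_n$. We consider two cases:

- **(A)** $X_1$ is integer valued and its support generates $\mathbb Z$;
- **(B)** $X_1$ has a bounded density.

For $n$ independent uniform variables the corresponding length is $(2+o(1))\sqrt n$ in probability ([Logan and Shepp, 1977], [Vershik and Kerov, 1977]). Its limit law was found in [Baik et al., 1999].

For random walks the problem was first studied in [Angel et al., 2017], where it is shown, assuming only finite variance, that
$$c\sqrt n\le \mathbf EL_n\le\sqrt n\,e^{C\sqrt{\ln n\ln\ln n}}.$$
That paper also proves $\mathbf EL_n\ge c\sqrt n\ln n$ for the simple random walk.

Simulations with uniform, Laplace and Gaussian steps in [Mendonça, 2017] indicated that the rescaled law of $L_n$ has a nondegenerate limit which does not depend on the steps. Mendonça asked whether this limit is a known distribution, and conjectured the leading term $e^{-1}\sqrt n\ln n$. Further numerical studies are [Börjes et al., 2019], [Mendonça et al., 2020] and [Mendonça and Freire, 2026]. To our knowledge no limit theorem for $L_n$ has been proved.

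Put $\theta=1$ in case (A) and $\theta=1/2$ in case (B). Define the *maximal drawup* by $DU_n=\max_{0\le s\le t\le n}(S_t-S_s)$. We will prove (Theorem 12) that
$$\frac{L_n}{\kappa\sqrt n\,(\ln n)^{3\theta/2}}-\frac{DU_n}{\sigma\sqrt n}\longrightarrow0\quad\text{in probability},\tag{1}$$
where
$$\kappa=\frac4\sigma\,\varphi_1(0)\Big(\frac\alpha3\Big)^{3/2}\ \text{ in case (A)},\qquad \kappa=4\,\varphi_{1/2}(0)\Big(\frac\alpha3\Big)^{3/4}\ \text{ in case (B)}.\tag{2}$$
Here $\alpha$ is the universal constant of [Otto et al., 2025], recalled in (4), and $\varphi_\theta$ is defined in (7). So the limit law is universal, as predicted, although the normalisation differs from the conjectured one.

**Remark 1.** No closed form for $\alpha$ is known to us. We do not prove (1) under the assumption of finite variance alone.

A related quantity is the upward truncated variation of [Łochowski, 2009],
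$$UTV^c[0,1]=\sup_j\ \sup_{0\le t_1<s_1<\dots<t_j<s_j\le1}\ \sum_{i=1}^j(B_{s_i}-B_{t_i}-c)_+ .$$
The idea of that paper is that a supremum over all strategies becomes exponentially integrable once every decision is charged a commission, and that this can be proved by a recursion based on the Markov property. A similar commission appears in our recursion in the scale. A subsequence is charged for its changes of slope and position. The charge keeps a stretched exponential moment bounded through all scales, yet it is too small to affect the leading constant. The stopping time argument of the same paper gives convergence of moments.

Other ingredients have the following origins. The branching structure of the simple random walk goes back to [Harris, 1952]. Improving a curve scale by scale, and bounding it by binning and counting, are methods of [Leighton and Shor, 1989], [Ding and Wirth, 2023] and [Otto et al., 2025]. Lemma 6 is in the spirit of the greedy lattice animal bounds of [Cox et al., 1993].

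The paper is arranged as follows. Section 2 describes subsequences by a branching process and approximates it by a Gaussian field. In Section 3 we calculate the optimal gain per level for the simple random walk, and in Section 4 we deduce (1). Section 5 contains applications. In the last section we return to truncated variation.

## 2. Branching description and its Gaussian approximation

The letters $C,c$ denote positive constants which may change from line to line. "Whp" means with probability tending to one, and $\|\cdot\|$ is the maximum norm.

Let $R$ be a simple random walk started at or below $0$. For $x\ge0$ let $\xi_{x,i}$ be the number of up-steps from $x$ between the $(i-1)$th and the $i$th down-step from $x$. These variables are independent with $\mathbf P(\xi=j)=2^{-j-1}$, so they have mean $1$ and variance $2$. Add independent copies for $i\le0$, and put $F_x(u)=\int_0^u\xi_{x,\lceil y\rceil}\,dy$ for real $u$.

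A sequence of real *slopes* $I=(I_0,\dots,I_{h-1})$ defines the *trajectory*
$$u_0=u,\qquad u_{x+1}=F_x(u_x+I_x),\qquad \Phi(u;I):=u_h .$$
The function $\Phi$ is continuous and nondecreasing in every argument. We write $\Phi(u;s)$ if all slopes equal $s$. The same notation applies to any *block* of consecutive levels, and disjoint blocks are independent.

A *program* is a sequence of nonnegative integer slopes. A *chain* is a set of down-steps of $R$ whose starting levels do not decrease in time. The program of a chain counts its steps from each level.

**Lemma 2.** *If a chain with program $I$ on the levels $0,\dots,h-1$ is completed by time $t$, then $\Phi(0;I)$ is at most the number of down-steps from $h$ made by time $t$. If a program satisfies $\Phi(0;I)=0$, then a chain with this program is completed before $R$ hits $h$.*

*Proof.* Take the first $I_0$ down-steps from $0$, then the next $I_1$ down-steps from $1$, and so on. No chain with program $I$ ends earlier than this greedy one. Let $t_x$ be the time at which it completes the levels below $x$.

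We claim that exactly $u_x$ down-steps from $x$ are made by time $t_x$. This is clear for $x=0$. If it holds for $x$, then $u_x+I_x$ such steps are made by time $t_{x+1}$. Either $t_{x+1}=0$, or the walk is below $x$ at that time. In both cases it has made $F_x(u_x+I_x)$ up-steps from $x$, and equally many down-steps from $x+1$. The claim for $x=h$ gives both assertions. ∎

Divide a block of $rh$ levels into $r$ sub-blocks of height $h$. Fix $a\ge1$ and a base point $(u^\circ,s^\circ)\in\mathbb R^2$. For $g=(g_0,\dots,g_r)\in\mathbb R^{r+1}$ let $u_x(g)$ be the trajectory which starts from $u^\circ+ahg_0$ and has slope $s^\circ+ag_i$ on the $i$th sub-block. Put
$$N_i(g)=\frac{u_{ih}(g)-u_{ih}(0)-ah(g_0+\dots+g_i)}{h\sqrt a},\qquad 0\le i\le r .$$

Let $y_g$ be the continuous function on $[0,r]$ with $y_g(0)=g_0$ and slope $g_i$ on $[i-1,i]$. Let $W$ be the continuous centred Gaussian field with $W(0)=0$ and
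$$\mathbf E\,(W(g)-W(g'))^2=2\int_0^r|y_g-y_{g'}| .$$
It is $\sqrt2$ times the signed integral of planar white noise under the graph of $y_g$. It has stationary increments, and $W(\lambda\,\cdot)$ has the law of $\sqrt\lambda\,W$.

**Lemma 3.** *Fix $r$.*

*(i) There is a variable $Y\ge1$ with $\mathbf Ee^{Y/C_r}\le2$ such that $\max_i|N_i(g)|\le Y(1+\|g\|)^{2/3}$ for all $g$.*

*(ii) If $a,h\to\infty$, with arbitrary base points, then $N_r$ converges in law to $W$, locally uniformly.*

*Proof.* We have $u_x(g)-u_x(g')=ah\,y_{g-g'}(x/h)+M_x$, where $M$ is a martingale. The increment $M_{x+1}-M_x$ is a sum of centred variables $\xi_{x,i}-1$ with weights in $[-1,1]$. The total absolute weight is
$$\Delta_x=|ah\,y_{g-g'}((x+1)/h)+M_x| .$$
Hence the increment has conditional variance $2\Delta_x+O(1)$, and its conditional moment-generating function is at most $e^{C\lambda^2\Delta_x}$ for $|\lambda|\le c$. Stop $M$ when $|M|$ exceeds $th\sqrt a$, and optimise in $\lambda$. This gives
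$$\mathbf P\big(\max_x|M_x|>th\sqrt a\big)\le2\exp\Big(-\frac{c_rt^2}{\|g-g'\|+t/\sqrt a}\Big).\tag{3}$$

Thus on the grid $a^{-1}\mathbb Z^{r+1}$ the increments of $N_i$ have exponential Orlicz norm at most $C_r\|g-g'\|^{1/2}$. Dudley's chaining bound gives asymptotic equicontinuity on the grid. It also bounds the norm of $\sup_{\|g\|\le2^j}|N_i(g)|$ by $C_r2^{j/2}$. By monotonicity of trajectories, both statements extend off the grid with an error $(r+1)/\sqrt a$. Summing over $j\ge0$ with weights $2^{-2j/3}$ proves (i).

By (3), $(ah^2)^{-1}\sum_x(2\Delta_x+O(1))\to2\int|y_{g-g'}|$ in probability. The fourth moments of the increments of $M/(h\sqrt a)$ have sum $O(1/h)$. Polarisation and the martingale central limit theorem give convergence of finite-dimensional laws, and (ii) follows. ∎

From now on $\ell=\ln r$, and large values of $r$ are powers of two. Put $|f|^2=r^{-1}\sum_{i=1}^rf_i^2$, and let
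$$\mathcal V=\Big\{f:\ f_0=0,\ \sum_if_i=0\Big\},\qquad \mathcal G=\{(g_0,\bar g,\dots,\bar g):\ 0\le g_0\le r,\ 0\le\bar g\le1\}.$$

Let $B_1,B_2,\dots$ be independent two-sided Brownian motions. By Theorem 2 of [Otto et al., 2025] there is $\alpha\in(0,\infty)$ such that
$$\lim_{r\to\infty}\frac1{r\ell^{3/4}}\,\mathbf E\sup_{f\in\mathcal V,\ |f|^2\le2}\ \sum_{i=1}^{r-1}B_i(y_f(i))=4\Big(\frac\alpha3\Big)^{3/4}.\tag{4}$$
By the same theorem, $-\alpha r\ell$ is the asymptotic minimum over $\mathcal V$ of the energy $\frac12\sum f_i^2-\sum B_i(y_f(i))$. We set $b=(8\alpha/3)^{3/4}$.

**Lemma 4.** *Let $\eta\in(0,1)$ and let $r$ be large enough.*

*(i) There is a set $\mathcal N\subset\{f\in\mathcal V:|f|\le1\}$ with $\ln\#\mathcal N\le Cr\ell$ such that*
$$\mathbf P\big(\min_{f\in\mathcal N}W(f)<-(1-\eta)br\ell^{3/4}\big)\ge1-\eta .$$

*(ii) There is $\Xi\ge0$ with $\mathbf P(\Xi>t)\le C_\eta e^{-ct^2}$, uniformly in $r$, such that for all $g^\circ\in\mathcal G$ and $f\in\mathcal V$, with $\rho=\max(1,|f|^2)$,*
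$$\frac{W(g^\circ)-W(g^\circ+f)}r\le(1+\eta)b\rho^{1/4}\ell^{3/4}+\Xi\rho^{3/8}.$$

*Proof.* For $f\in\mathcal V$ we have
$$\int|y_f|\le\sum_i|y_f(i)|\le\int|y_f|+\sum_i|f_i| .$$
Moreover $\mathbf E\sup_{|f|\le1}\sum_iB_i(f_i)\le r+r\,\mathbf E\sup_t(B_1(t)-t^2)\le Cr$. The Sudakov–Fernique inequality, scaling and (4) therefore give
$$\mathbf E\sup_{f\in\mathcal V,|f|\le1}W(f)/r=(b+o(1))\ell^{3/4}.$$
The variables in this supremum have variance at most $2$. So its deviations from the mean are sub-Gaussian, uniformly in $r$.

By Dudley's bound, the expected supremum of $|W(g)-W(g')|$ over $\|g\|,\|g'\|\le r^2$ with $\|g-g'\|\le r^{-5}$ tends to $0$. Taking an $r^{-5}$-net and using symmetry proves (i).

Let $X(\rho)$ be the supremum of the left side in (ii) over $g^\circ\in\mathcal G$ and $|f|^2\le\rho$. An $r^{-5}$-net of $\mathcal G$ has polynomially many points. By stationarity of increments and concentration,
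$$\mathbf EX(1)\le(b+o(1))\ell^{3/4}+C\sqrt\ell .$$
For $\rho\ge1$, scaling shows that $\rho^{-1/4}X(\rho)$ is stochastically smaller than $X(1)$. Put $\rho_i=(1+\eta)^i$. Then (ii) holds with
$$\Xi=2\sup_{i\ge0}\rho_i^{-1/8}\big(\rho_i^{-1/4}X(\rho_i)-\mathbf EX(1)\big)_+ ,$$
because $\mathbf P(\Xi>t)\le\sum_i\exp(-ct^2\rho_i^{1/4})$. ∎

Informally, spreading the slopes with variance $\rho$ per unit of logarithmic scale allows their mean to grow at rate $b\rho^{1/4}$. This suggests the following equation for functions $v(\tau,z)$ with $v_z>0>v_{zz}$:
$$v_\tau=\mathcal H[v]:=\sup_{\rho>0}\Big(b\rho^{1/4}v_z+\frac\rho2v_{zz}\Big)=2^{2/3}\alpha\,v_z^{4/3}(-v_{zz})^{-1/3}.\tag{5}$$

**Lemma 5.** *Let $\theta\in\{1/2,1\}$. The problem*
$$m'=\theta-1+\frac{m+z}{m^3},\qquad m(0+)=0,\tag{6}$$
*has a unique positive solution on $(0,\infty)$. The function*
$$\varphi_\theta(z)=z^\theta\exp\Big(\theta\int_z^\infty\Big(\frac1y-\frac1{y+m(y)}\Big)dy\Big)\tag{7}$$
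*has a finite positive limit $\varphi_\theta(0)$ at zero, and $\varphi_\theta'(0+)=\infty$. It satisfies $\varphi_\theta(z)\ge z^\theta$, with $\varphi_\theta(z)\sim z^\theta$ at infinity. The function*
$$v(\tau,z)=t^{3\theta/2}\varphi_\theta(zt^{-3/2}),\qquad t=2^{5/3}\alpha\tau/3,$$
*solves (5). It has $v_\tau,v_z,v_{zzz}>0>v_{zz}$. As $z\to\infty$, $v_\tau=O(\sqrt z)$ locally uniformly in $\tau>0$.*

*Proof.* The right side of (6) decreases in $m$, which gives uniqueness.

Solutions with small $m(0)>0$ are increasing, since at a first zero of $m'$ we would have $m''=m^{-3}>0$. They satisfy $(m^4)'\le4(m+z)$, and $(m^3)'\ge3\theta$ while $m\le1$. Their monotone limit as $m(0)\downarrow0$ therefore solves (6). It is nondecreasing, with $m^3\sim3z$ at zero and $m=O(\sqrt z)$ at infinity.

Since $\varphi'=\theta\varphi/(z+m)$, the stated limits follow. Also $\theta\varphi-z\varphi'=m\varphi'$ and $\varphi''=-\varphi'/m^3$, whence $\varphi'''>0$. Both sides of (5) equal $2^{2/3}\alpha\,t^{3\theta/2-1}m\varphi'$. ∎

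For later use we note that, with $k=\frac12\ln n$,
$$v(1,0)\,k^{3\theta/2}=2^\theta\varphi_\theta(0)\Big(\frac{\alpha\ln n}3\Big)^{3\theta/2}.\tag{8}$$

## 3. Calculation of the optimal gain per level

We begin with the estimate in which the commission appears. To a sequence $(p_i,q_i)_{i=1}^r$ in $\mathbb Z^2$, with $p_0=0$, we assign the commission
$$\Pi=\frac1r\sum_{i=1}^r\big(|p_i-p_{i-1}|^{1/2}+|q_i|^{1/2}\big).$$

**Lemma 6.** *Let $(\mathcal F_i)$ be a filtration. Let $T_i(p,q)$ be $\mathcal F_i$-measurable with $\mathbf E[\exp(T_i(p,q)_+^{1/6})\mid\mathcal F_{i-1}]\le2$. Put*
$$\Gamma=\sup\Big\{\frac1r\sum_iT_i(p_i,q_i)-\Pi\Big\},$$
*the supremum being over all sequences. There is an absolute constant $K$ such that $\mathbf E\exp(2(\Gamma-K)_+^{1/6})\le2$ for all large $r$.*

*Proof.* Define
$$Z=\sum_{j\ge0}\ \sum_{0=i_0<\dots<i_j\le r}\ \sum_{(p'_l,q'_l)_{l\le j}}\ \prod_{l=1}^j\frac{c_0\exp\big(T_{i_l}(p'_l,q'_l)_+^{1/6}\big)}{(i_l-i_{l-1})^2(1+|p'_l-p'_{l-1}|)^2(1+|q'_l|)^2},$$
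where $p_0'=0$. Then $Z\ge1$. If the absolute constant $c_0$ is small, successive conditioning gives $\mathbf EZ\le2$.

Fix a sequence, and let $T_{(j)}$ be the $j$th largest of the numbers $T_i(p_i,q_i)_+$. Keep only the term of $Z$ formed by the $j$ largest of them. Subadditivity of the square root and concavity of the logarithm give
$$jT_{(j)}^{1/6}\le\ln Z+Cj\big(1+\ln(r/j)+\ln(1+\Pi)\big).$$
Divide by $j$, take sixth powers and average over $j$. We obtain
$$\frac1r\sum_jT_{(j)}\le\frac Cr(\ln Z)^6+C+C\ln^6(1+\Pi)\le\frac Cr(\ln Z)^6+K+\Pi .$$
Hence $2(\Gamma-K)_+^{1/6}\le\ln Z$ for large $r$. ∎

**Lemma 7.** *Let $\theta\in\{1/2,1\}$ and $\varepsilon>0$. There is $r$ with the following property. Whp as $k\to\infty$, uniformly in $h=r^j\le e^k$, every program on $h$ levels with $\Phi(0;I)\le kh/2$ satisfies*
$$\frac1h\sum_xI_x^\theta\le(v(1,0)+\varepsilon)k^{3\theta/2}.$$

*Proof.* **A supersolution.** Let $\chi(z)=(1+z)^{5/6}$, and on $[0,1]\times[0,\infty)$ put
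$$\psi(\tau,z)=v(\tau+\delta,z+\delta)+\delta e^{C_0\tau}\chi(z).$$
The operator $\mathcal H$ is sublinear, and $\mathcal H[\chi]\le C\chi$. Choose $C_0$ large and then $\delta$ small. Then $\psi(0,z)\ge z^\theta$, $\psi(1,0)<v(1,0)+\varepsilon/2$, and
$$\mathcal H[\psi]+\delta\chi\le\psi_\tau\le C\chi,\qquad 0<\psi_z\le C,\qquad c(1+z)^{-7/6}\le-\psi_{zz}\le C.\tag{9}$$

**The recursion.** The *mean slope* $s(u,I)$ of a program is the largest $s\ge0$ with $\Phi(u;s)=\Phi(u;I)$. It exists by continuity and monotonicity.

For a block of height $h=r^j\le e^k$, a *cell* is a set $Q=[u^\circ,u^\circ+kh)\times[s^\circ,s^\circ+k)$. Put $\tau_j=j\ell/k$ and
$$T_j(Q)=k\sup\Big\{\frac1h\sum_x\Big(\frac{I_x}{k^{3/2}}\Big)^\theta-\psi\Big(\tau_j,\frac{s(u,I)}{k^{3/2}}\Big):\ (u,s(u,I))\in Q\Big\}.$$
We will show that, for all cells and all large $k$,
$$\mathbf E\exp\big((T_j(Q)-K_j)_+^{1/6}\big)\le2,\tag{10}$$
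with $K_j$ bounded independently of $j$ and $k$.

This suffices. Indeed, $\Phi(0;k)$ has mean $kh$ and variance at most $2kh^2$, so whp it exceeds $kh/2$. The programs in the lemma then belong to the cell with corner $(0,0)$, and (10) shows that $T_j(Q)_+/k\to0$ in probability.

For $j=0$ we have $s(u,I)\ge I_0$, so $T_0\le0$. Assume (10) for $h=r^j$, and consider a block of height $rh$ with a cell $Q$. We use Lemma 3 with $a=k$ and with the corner of $Q$ as base point.

Let $(u,I)$ have mean slope $s$, with $(u,s)\in Q$. Let $s_i$ be the mean slope of its trajectory on the $i$th sub-block. Write
$$u=u^\circ+khg_0,\qquad s=s^\circ+k\bar g,\qquad s_i=s^\circ+kg_i .$$
Put $g^\circ=(g_0,\bar g,\dots,\bar g)\in\mathcal G$ and $f=g-g^\circ$. Put also $z=sk^{-3/2}$ and $z_i=s_ik^{-3/2}=z+f_i/\sqrt k$. The trajectories given by $g$ and $g^\circ$ have the same end point, so
$$\frac kr\sum_i(z_i-z)=\frac{\sqrt k}r\sum_if_i=\frac{N_r(g^\circ)-N_r(g)}r .\tag{11}$$

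On the $i$th sub-block we are in the cell with corner $(u_{(i-1)h}(0)+khp_i,\ s^\circ+kq_i)$, where
$$p_i=\lfloor g_0+\dots+g_{i-1}+N_{i-1}(g)/\sqrt k\rfloor,\qquad q_i=\lfloor g_i\rfloor .$$
For given $(p_i,q_i)$ this cell depends only on lower levels, so (10) applies to it conditionally. The commission of this sequence satisfies, with an absolute constant $C$,
$$\Pi\le C(1+|f|^{1/2})+\big(2\max_i|N_i(g)|/\sqrt k\big)^{1/2}.\tag{12}$$

Adding and subtracting $\Pi$, we get
$$T_{j+1}(Q)-K_j\le\Gamma+A.\tag{13}$$
Here $\Gamma$ is as in Lemma 6, and $A$ is the supremum over all $(u,I)$ considered of
$$\mathcal A=k\Big[\frac1r\sum_i\psi(\tau_j,z_i)-\psi(\tau_{j+1},z)\Big]+\Pi .$$

**A crude bound for $A$.** Taylor's formula, (9), (11), (12) and Lemma 3(i) give
$$\mathcal A\le C_rY(1+\|f\|)^{2/3}-\frac{c_r\|f\|^2}{(1+z+\|f\|)^{7/6}}-\delta\ell\chi(z).$$
Consider the cases $\|f\|\ge1+z$ and $\|f\|<1+z$ separately, and use Young's inequality. This yields
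$$\mathcal A\le C_rY^5-c_r\|f\|^{5/6}-c_r\chi(z).\tag{14}$$
In particular, for fixed $r$ the variables $\exp(2(A+K)_+^{1/6})$ are uniformly integrable.

**A sharp bound for $A$.** We claim that, if $r$ is fixed large enough, then for all sufficiently large $k$ and $h$ and for all cells,
$$\mathbf E\exp\big(2(A+K)_+^{1/6}\big)\le2.\tag{15}$$
It is enough to consider sequences with $k,h\to\infty$ along which $\tau_j\to\tau$ and $s^\circ k^{-3/2}\to z\in[0,\infty]$. If $z=\infty$, then $A\to-\infty$ in probability by (14), and we are done.

Let $z<\infty$. By Lemma 3 and Skorokhod's representation, we may assume along a subsequence that $Y$ converges and that $N_r\to W$ locally uniformly, almost surely. By (14), only bounded $f$ contribute to $(A+K)_+$. By (11), their limit points lie in $\mathcal V$. At such a limit point $\mathcal A$ is asymptotically at most
$$\psi_z\frac{W(g^\circ)-W(g^\circ+f)}r+\frac{|f|^2}2\psi_{zz}+C(1+|f|^{1/2})-\ell\psi_\tau .$$
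By Lemma 4(ii) and (5), this does not exceed
$$\ell\Big(\frac{(1+\eta)^{4/3}}{(1-\eta)^{1/3}}\mathcal H[\psi]-\psi_\tau\Big)+\sup_{\rho\ge1}\Big(C(1+\Xi)\rho^{3/8}+\frac{\eta\rho}2\psi_{zz}\Big).$$

By (9) we can choose $\eta$, independently of $r,\tau,z$, so that the first term is at most $-\delta\ell\chi(z)/2$. The second term is at most
$$C(1+\Xi)^{8/5}(1+z)^{7/10}\le\chi(z)+C'(1+\Xi)^{10},$$
with constants independent of $r$. So for large $r$,
$$\limsup\,(A+K)_+\le\big(K+C'(1+\Xi)^{10}-\delta\ell/4\big)_+ .$$
The tails of $\Xi$ are Gaussian uniformly in $r$. By uniform integrability, the upper limit of the expectation in (15) is therefore less than $2$ once $r$ is large. This proves (15).

**Conclusion.** The function $y\mapsto y_+^{1/6}$ is subadditive. So (13), (15), Lemma 6 and the Cauchy–Schwarz inequality give (10) with $K_{j+1}=K_j$ whenever $h$ is large. For the bounded number of initial values of $j$, (14) gives (10) with $K_{j+1}=K_j+C_r$. ∎

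For the opposite bound we improve a program in stages. Suppose a program is constant on each of $\nu$ blocks of height $rh$. In a block with slope $s$, entered at position $u$, we call a vector $(s_1,\dots,s_r)$ of nonnegative integer slopes for the sub-blocks *admissible* if it leads to an end point not exceeding $\Phi(u;s)$.

A *rule* assigns to every stage and every slope a deterministic list of at most $\Lambda$ vectors. A block is *active* if its list is not empty.

In one *stage* we scan the blocks upwards. In each block we replace the slope by the first listed vector that is admissible from the current position, if there is one, and call this a *success*. We then cut every sub-block into $M$ equal blocks. By monotonicity, a stage does not increase $\Phi(0;I)$.

**Lemma 8.** *Suppose that, for every fixed integer entrance position, every nonempty list contains an admissible vector with probability at least $p$. Let $4\ln(\Lambda+1)\le\eta^2rM$. Let the initial program have $\nu_0$ blocks and belong to a deterministic set of size at most $e^{\eta^2\nu_0/2}$. Then, whp as $\nu_0\to\infty$, at every stage the proportion of successes is at least $p$ times the proportion of active blocks, minus $\eta$.*

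*Proof.* Stage $j$ has $\nu_j=(rM)^j\nu_0$ blocks. For a deterministic input program, the Azuma–Hoeffding inequality bounds the probability of the opposite event by $e^{-2\eta^2\nu_j}$. The number of possible inputs is at most
$$e^{\eta^2\nu_0/2}(\Lambda+1)^{2\nu_j/(rM)}\le e^{\eta^2\nu_j}.$$
It remains to sum over inputs and stages. ∎

**Lemma 9.** *Let $\theta\in\{1/2,1\}$, $\varepsilon>0$ and $k=\ln H$. Whp as $H\to\infty$, there is a program on $H$ levels with $\Phi(0;I)=0$ and*
$$\frac1H\sum_xI_x^\theta\ge(v(1,0)-\varepsilon)k^{3\theta/2}.$$

*Proof.* Take $\delta>0$ so small that $v(\delta,z)\le(1+\varepsilon)z^\theta+\varepsilon$ for all $z$. This is possible by Lemma 5.

We use two phases. Together they divide the height of the blocks by a deterministic integer $P\le Ce^{(1-\delta)k}$. We start from the zero program on $\lfloor H/(P\lceil k\rceil)\rfloor$ blocks of height $P\lceil k\rceil$. The remaining $o(H)$ levels keep slope zero. Thus all heights and all numbers of blocks tend to infinity, and $\Phi(0;I)=0$ throughout.

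**First phase.** Let $r=2$ and $s_*=\lceil z_0k^{3/2}\rceil$, with $z_0>0$ to be chosen. Slopes $s\ge s_*$ are inactive. For other slopes the list has one element, depending on a large constant $s_1$.

- If $s_1\le s<s_*$, we use $(s+q^2+q,\ s-q^2)$ with $q=\lfloor s^{1/3}\rfloor$. With $a=q^2$, admissibility means $N_2(0,1+1/q,-1)\le-1$. By Lemma 3(ii) its probability is bounded below.
- If $s<s_1$, we use $(s+1,s)$. The difference between the new and the old trajectory has mean $h$ at the middle of the block, and then evolves as a branching process. Each of its individuals dies out within $h$ generations with probability $h/(h+1)$. By Jensen's inequality, the vector is admissible with probability at least $1/e$.

Let $p>0$ be a common lower bound for these probabilities. A success raises the block average of $(1+s)^{2/3}$ by at least some $c>0$; in the first case the increase tends to $2/9$ as $s\to\infty$. Slopes stay below $2s_*$, so the overall average never exceeds $2z_0^{2/3}k$.

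Apply Lemma 8 with $\eta=p\delta/2$ and a suitable constant $M$. The proportion of active blocks does not increase. While it is at least $\delta$, each stage raises the average by at least $cp\delta/2$. Hence it is below $\delta$ after $\lceil C_\delta z_0^{2/3}k\rceil$ stages.

Choose $z_0$ so small that these stages divide the height by at most $e^{\delta k}$. Finally, lower the slopes that are at least $s_*$ to $s_*$, and the others to $0$.

**Second phase.** For $\tau\in[0,1]$ put
$$\psi(\tau,z)=v(\tau+\delta,z)-\delta'v_z(\tau+\delta,z),$$
with $\delta'>0$ so small that $\psi(\tau,z_0)\ge v(\tau+\delta,0)-\delta$ for all such $\tau$. Let $\rho=\rho(\tau,z)$ be the maximiser in (5) for $v(\tau+\delta,z)$. Differentiating (5) in $z$ shows that $v_z$ solves the same linear equation as $v$. Hence
$$\psi_\tau=b\rho^{1/4}\psi_z+\frac\rho2\psi_{zz},\qquad \psi_{zz}<0.\tag{16}$$
By Lemma 5 there are $0<z_-<z_0<z_+$ such that $\psi\le(1+\varepsilon)z^\theta$ for $z\notin[z_-,z_+]$.

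Take $\eta$ small, then $r$ large, and put $M=\lceil\ell^2\rceil$. We run $J=\lfloor(1-3\delta)k/\ell\rfloor$ stages, labelled by $\tau=J\ell/k,\dots,\ell/k$. They divide the height by at most $e^{(1-2\delta)k}$.

A slope $s$ is active if $z=sk^{-3/2}\in[z_-,z_+]$. Its list consists of the vectors
$$s_i=s+\big\lfloor af_i+(1-\eta)b\rho^{1/4}\ell\sqrt k\big\rfloor,\qquad a=k\sqrt{\rho\ell},\quad f\in\mathcal N,$$
with $\mathcal N$ from Lemma 4(i). By Lemma 3(ii), the resulting changes of the end point, divided by $h\sqrt a$, converge jointly in law to $(1-\eta)br\ell^{3/4}+W(f)$. So for large $k$ some listed vector is admissible with probability at least $1-2\eta$.

The condition on $M$ in Lemma 8 holds, because $\ln\#\mathcal N\le Cr\ell$. The condition on the initial program holds once we cut every block of the first phase into a large constant number of pieces. Thus whp, at every stage, active blocks without success form a proportion at most $3\eta$.

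Give each level the *potential* $\psi(\tau,z)$. When a level becomes inactive we freeze its potential, and levels of slope $0$ get potential $0$. By Taylor's formula, $\sum f_i=0$, $|f|\le1$ and (16), a success changes the average potential of its block by at least
$$\frac\ell k\Big(-\psi_\tau+(1-\eta)b\rho^{1/4}\psi_z+\frac\rho2\psi_{zz}-o(1)\Big)\ge-\frac{C\eta\ell}k .$$
An active block without success loses at most $C\ell/k$. Here $C$ does not depend on $\eta$ or $r$. So the whole phase loses at most $C\eta$ on average.

At the end, the potential of a level with slope $zk^{3/2}$ is at most $(1+\varepsilon)z^\theta+\varepsilon$. Therefore
$$\frac{1+\varepsilon}H\sum_x\Big(\frac{I_x}{k^{3/2}}\Big)^\theta+\varepsilon\ge(1-\delta)\big(v(1-3\delta,0)-\delta\big)-C\eta-o(1).$$
Since $\varepsilon$, then $\delta$, then $\eta$ may be taken arbitrarily small, the lemma follows. ∎

## 4. Calculation of the limit law

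Consider the strips $J_x=[xw,(x+1)w)$, where $w=1$ in case (A) and $w$ is a small constant in case (B). We use Kac's formula. If $S$ starts uniformly on $J_x$, then its expected occupation measure before the return to $J_x$ is $w^{-1}$ times Lebesgue measure. In case (A) the walk starts at $x$, and this measure is the counting measure.

**Lemma 10.** *(i) For $h\ge1$ and every starting point, the expected number of visits to $[-h,h]$ before the next entrance to $J_0$ is at most $Ch^2/w$.*

*(ii) In case (B) the entrance point has density $(1+o(1))/w$ on $J_0$ as $w\to0$, uniformly on $J_0$ and in the starting point.*

*Proof.* Start in $[-h,h]$, and let $V$ count the visits to $J_0$ at times in $[t_0h^2,2t_0h^2]$, where $t_0$ is a large constant. The local limit theorem gives $\mathbf EV\ge cwh$ and $\mathbf EV^2\le C(1+wh)\mathbf EV$. So $\mathbf P(V>0)\ge cw$, and the Markov property gives (i).

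Let $p$ be the step density and $p_2=p*p$. Let $G$ be the expected occupation measure before the entrance. Decomposing according to the last two steps shows that the entrance density at $y\in J_0$ differs from $\int p_2(y-u)G(du)$ by at most $\sup p$.

The function $p_2$ is uniformly continuous, and $p_2(u)\le2\sup p\cdot\mathbf P(|X_1|\ge|u|/2)$. By (i), $G([i,i+1])\le C(1+i^2)/w$. By dominated convergence, the oscillation of the entrance density on $J_0$ is $o(1/w)$. Its integral is $1$, which proves (ii). ∎

Given a small $\varepsilon>0$, in case (B) we fix $w$ so that the error $o(1)$ in (ii) is at most $\varepsilon$ for both widths $w$ and $2w$. Put $U(s)=s$ in case (A) and $U(s)=2\sqrt s$ in case (B).

**Lemma 11.** *Let $\eta>0$ be small and $h=w\lfloor n^{2\eta}\rfloor$. Whp the following holds for all integers $x$ and all time intervals in $[1,n]$. If during the interval $S$ makes $sh^2$ visits to $[xh,(x+1)h)$, with $s\ge(\ln n)^{5/4}$, then these visits contain a nondecreasing subsequence of length at least $(1-C\varepsilon)hU(s)$. Here $C$ is absolute.*

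*Proof.* Whp only $|x|\le n$ matter. So it suffices to get a superpolynomially small probability of failure for fixed $x$, $s$ and starting time.

The big strip consists of $d=h/w$ thin strips. Collect $q=\lfloor(1-4\varepsilon)sw^2\rfloor$ visits to the lowest one, then $q$ visits to the next one, and so on. Cut this procedure into pieces at each collected visit. While waiting to enter a new thin strip, cut it also at each visit to the previous one.

A waiting piece ends in the new strip with conditional probability at least $c$. Hence, apart from a superpolynomially small probability, there are at most $d(q+(\ln n)^{9/8})$ pieces.

Let $Z_i$ count the visits to the big strip during the $i$th piece. By Lemma 10(i) and the Markov property, conditionally on the start of this piece,
$$\mathbf EZ_i^j\le j!\,(Ch^2)^{j-1}\,\mathbf EZ_i,\qquad \mathbf EZ_i\le Ch^2 .$$
For $i\ge2$, condition instead on the past up to the start of the previous piece. Then $Z_i$ has mean at most $(1+\varepsilon)d$, by Kac's formula and Lemma 10(ii). So for $\lambda=c\varepsilon/h^2$ the conditional mean of $e^{\lambda Z_i}$ is at most $e^{(1+3\varepsilon)\lambda d}$.

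Treat odd and even $i$ separately, and use the Cauchy–Schwarz and Markov inequalities. Since $(1+3\varepsilon)d^2q\le(1-\varepsilon)sh^2$, the sum of $Z_i$ over the above number of pieces reaches $sh^2$ with probability at most $Ce^{-cs}$. Otherwise the procedure ends within the given interval.

In case (A) the $dq$ collected visits form the required subsequence.

In case (B), by Lemma 10(ii), each collected point can be generated so that it is uniform in its thin strip with probability $1-\varepsilon$, independently of the past. By the Logan–Shepp–Vershik–Kerov theorem, a thin strip then yields an increasing subsequence of length $(2-3\varepsilon)\sqrt q$ with conditional probability at least $1-\varepsilon$. With probability at least $1-e^{-cd}$, this happens in at least $(1-2\varepsilon)d$ strips. We concatenate these subsequences. ∎

We need one more elementary bound. Let $Y_i\ge0$ be adapted to a filtration $(\mathcal F_i)$. Suppose that the law of $Y_i$ given $\mathcal F_{i-2}$ stochastically dominates a fixed law on $[0,\infty)$ with mean $\mu$. Then
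$$\mathbf P\big(Y_1+\dots+Y_j<(1-\varepsilon)\mu j-t\big)\le2e^{-ct}.\tag{17}$$
Indeed, for small $\lambda$ the conditional mean of $e^{-\lambda Y_i}$ is at most $e^{-(1-\varepsilon)\lambda\mu}$, and odd and even terms may be treated separately. With $t=C\ln n$, (17) can be used for polynomially many sums at once.

We can now prove the main result.

**Theorem 12.** *In cases (A) and (B), the convergence (1) holds with the constants (2). In particular,*
$$\frac{L_n}{\kappa\sqrt n\,(\ln n)^{3\theta/2}}\ \Longrightarrow\ D:=\max_{0\le s\le t\le1}(B_t-B_s).$$

*Proof.* The second statement follows from the first by Donsker's theorem. Let $k=\frac12\ln n$.

**Upper bound.** Use a Skorokhod embedding $S_t=B(T_t)$, where the increments of $(T_t)$ are i.i.d. with mean $\sigma^2$. Let $R$ be the simple random walk of the successive passages of $B/w$ through the integers. It makes $O(n)$ steps before $T_n$, in probability.

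By Tanaka's formula, the local time of $B$ at $y$ up to $T_1$ has mean $\mathbf E|X_1-y|-|y|$. This function has integral $\sigma^2$. In case (A) it is linear between integers, so its sum over $\mathbb Z$ is also $\sigma^2$. By Kac's formula, the local time at $xw$ between two consecutive visits of $S$ to $J_x$ has mean $\sigma^2/w$ when the first visit is uniform.

The down-steps of $R$ from $x$ correspond to the excursions of $B$ below $xw$ of depth at least $w$. In the local time at $xw$ these form a Poisson process of rate $1/(2w)$.

We now use Lemma 10(ii) and apply (17) twice. Whp, for all $x$ and all time intervals in $[1,n]$,
$$V\le(1+C\varepsilon)\frac{2w^2}{\sigma^2}\,I+C_\varepsilon\ln n.\tag{18}$$
Here $V$ is the number of visits of $S$ to $J_x$ during the interval, and $I$ is the number of down-steps of $R$ from $x$ completed in the corresponding Brownian interval.

Take any nondecreasing subsequence. It meets at most $DU_n/w+2$ strips, all within a range of that length. For each strip $J_x$ that it meets, consider the time interval which begins after its last point in the lower strips (or at time $1$) and ends with its last point in $J_x$. Let $V_x$ and $I_x$ be the two counts for this interval, and let both be zero for the other strips. The intervals are disjoint and ordered, so $I=(I_x)$ is the program of a chain.

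Let $r$ be given by Lemma 7, and let $h=r^j\in(\varepsilon\sqrt n/r,\varepsilon\sqrt n]$. Up to an arbitrarily small probability, the strips visited are covered by a bounded number of fixed blocks of height $h$. Precede $R$ by an independent walk running from the bottom of these blocks to $0$. This adds $O(n)$ steps in probability.

At the top of each block there are then $O(\sqrt n)=o(kh)$ down-steps, in probability. By Lemmas 2 and 7, for both $\vartheta=1$ and $\vartheta=1/2$, whp all subsequences satisfy
$$\sum_xI_x^\vartheta\le\Big(\frac{DU_n}w+3\varepsilon\sqrt n\Big)(v(1,0)+\varepsilon)k^{3\vartheta/2},\tag{19}$$
where $v$ corresponds to the exponent $\vartheta$.

In case (A) the length of the subsequence is at most $\sum V_x$. So (18), (19) and (8) give the upper bound in (1).

In case (B), fix for the moment a deterministic sequence $(V_x)$ indexed by $|x|\le N=\sqrt n\ln\ln n$. Collect successively $V_x$ visits to $J_x$, in increasing order of $x$. Let $\Lambda_x$ be the length of the longest increasing subsequence of the points collected in $J_x$.

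Each point has conditional density at most $(1+\varepsilon)/w$. By rejection sampling, the points collected in $J_x$ form a subsequence of an i.i.d. uniform sequence. The number of terms used is a sum of $V_x$ independent geometric variables with mean $1+\varepsilon$.

For $j$ uniform points, the longest increasing subsequence has median length $M_j\sim2\sqrt j$. It reaches $M_j+t$ with probability at most $2\exp(-t^2/(4(M_j+t)))$ ([Talagrand, 1995], Section 7.1). Consequently, conditionally on the earlier strips,
$$\mathbf P\big(\Lambda_x\ge(2+C\varepsilon)\sqrt{V_x}+t\big)\le C_\varepsilon e^{-c_\varepsilon t}.$$

There are at most $e^{CN\ln\ln n}$ sequences with $\sum V_x\le\sqrt n\ln^2n$. By the exponential Markov inequality, whp all of them satisfy
$$\sum_x\Lambda_x\le(2+C\varepsilon)\sum_x\sqrt{V_x}+C_\varepsilon N\ln\ln n.$$
By (18) and (19) with $\vartheta=1$, whp the sequence $(V_x)$ of every nondecreasing subsequence is among these. The length of that subsequence is at most $\sum\Lambda_x$, hence at most
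$$(1+C\varepsilon)\frac{2\sqrt2\,w}\sigma\sum_x\sqrt{I_x}+O\big(N\sqrt{\ln n}\big).$$
Now (19) with $\vartheta=1/2$ and (8) give the upper bound in (1).

**Lower bound.** We first show that for all fixed $y>0$ and $\kappa'<\kappa$,
$$\mathbf P\Big(\max_{t\le n}S_t\ge y\sigma\sqrt n,\quad L_n<\kappa'y\sqrt n\,(\ln n)^{3\theta/2}\Big)\to0.\tag{20}$$
Fix a small $\eta>0$. Since all moments are finite, by [Komlós et al., 1976] there is a coupling in which whp $\sup_{t\le n}|S_{\lceil t\rceil}-\sigma B_t|\le n^\eta$.

Let $h$ be as in Lemma 11, and let $R$ now be the simple random walk embedded in $\sigma B/h$. Put $H=\lfloor y\sigma\sqrt n/h\rfloor-1$, so that $\ln H=(1-4\eta+o(1))k$. By Lemmas 9 and 2, whp a chain with
$$\sum_xI_x^\theta\ge H(v(1,0)-\varepsilon)(\ln H)^{3\theta/2}\tag{21}$$
is completed before $R$ hits $H$. If $S$ reaches $y\sigma\sqrt n$ by time $n$, then whp the chain is completed by time $n$.

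Consider the time spent by $\sigma B/h$ in $[x+\varepsilon,x+1-\varepsilon]$ between consecutive down-steps from $x$. These times, divided by $h^2$, are i.i.d. with a fixed law of mean $2(1-2\varepsilon)/\sigma^2$. By (17) and the coupling, whp there are disjoint time intervals, ordered by $x$, in which $S$ makes at least
$$\Big(\frac{2(1-3\varepsilon)}{\sigma^2}I_x-C_\varepsilon\ln n\Big)h^2$$
visits to $[xh,(x+1)h)$.

Apply Lemma 11 to these intervals and concatenate. This gives
$$L_n\ge(1-C\varepsilon)\,h\sum_xU(2I_x/\sigma^2)-O\big(\sqrt n\,(\ln n)^{5\theta/4}\big).$$
Together with (21) and (8), and since $\varepsilon$ and $\eta$ are arbitrary, this proves (20).

Finally, fix an integer $j$. Apply (20) to the walks restarted at the times $\lfloor in/j\rfloor$, $0\le i<j$, and run until time $n$, for all heights $l\sigma\sqrt n/j$ with $1\le l\le j^2$. This involves finitely many events. By Donsker's theorem, the largest of these heights that is attained differs from $DU_n$ by at most $\varepsilon\sqrt n$, with probability arbitrarily close to one when $j$ and then $n$ are large. This gives the lower bound in (1). ∎

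## 5. Examples of applications

Write $a_n=\kappa\sqrt n\,(\ln n)^{3\theta/2}$.

### 5.1. Convergence of moment-generating functions

We cut the path at stopping times, as in Section 2 of [Łochowski, 2009]. Such a cut was used for the tails of $L_n$ in [Angel et al., 2017].

**Theorem 13.** *For every complex $\lambda$ we have $\mathbf Ee^{\lambda L_n/a_n}\to\mathbf Ee^{\lambda D}$.*

*Proof.* Stop the walk each time the piece since the last stop contains a nondecreasing subsequence of length $\lceil a_n\rceil$. If $\nu$ stops occur by time $n$, then $L_n\le(\nu+1)\lceil a_n\rceil$.

The durations of the pieces are i.i.d. Let $p>0$. By Theorem 12 there is $\delta>0$ such that, for large $n$, a duration is at most $\delta n$ with probability at most $p$. At most $1/\delta$ of the completed pieces last longer than $\delta n$. Hence
$$\mathbf P(\nu\ge j)\le2^jp^{\,j-1/\delta}.$$
Since $p$ is arbitrary, all exponential moments of $L_n/a_n$ are bounded in $n$. The claim follows from Theorem 12 by uniform integrability. ∎

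### 5.2. Exact formulas for the mean, the variance and the scaling function

By Lévy's theorem, $D$ has the law of $\max_{t\le1}|B_t|$. Thus $\mathbf ED=\sqrt{\pi/2}$ and $\mathbf ED^2=2G$, where $G$ is Catalan's constant. Theorem 13 gives
$$\mathbf EL_n\sim\kappa\sqrt{\frac{\pi n}2}\,(\ln n)^{3\theta/2},\qquad \frac{\operatorname{Var}L_n}{(\mathbf EL_n)^2}\to\frac{4G}\pi-1\approx0.166 .$$
The classical series for the law of $\max_{t\le1}|B_t|$ then gives, for $x>0$,
$$\lim_{n\to\infty}\mathbf P\big(L_n\le x\,\mathbf EL_n\big)=\frac4\pi\sum_{j=0}^\infty\frac{(-1)^j}{2j+1}\exp\Big(-\frac{(2j+1)^2\pi}{4x^2}\Big).$$
This formula has no free parameter. It covers the uniform, Laplace and Gaussian walks of [Mendonça, 2017], as well as the simple random walk.

## 6. Interpretation of upward truncated variation in terms of subsequences

Let $L(E)$ and $DU(E)$ denote the length of the longest nondecreasing subsequence and the maximal drawup of $S$ on a time interval $E$. Suppose that a subsequence may consist of several increasing runs, and that every run costs a commission $ca_n$, where $c>0$. The best net length, in units of $a_n$, is
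$$L_n^c=\max\sum_i\big(L(E_i)/a_n-c\big)_+ ,$$
the maximum being over families of disjoint intervals $E_i\subset[1,n]$.

**Theorem 14.** *For every $c>0$, the variable $L_n^c$ converges in law to $UTV^c[0,1]$.*

*Proof.* Apply (1) to the intervals with end points in a fixed finite grid. Both $L(E)$ and $DU(E)$ increase with $E$, and the rescaled walk is asymptotically equicontinuous. It follows that
$$\max_E\Big|\frac{L(E)}{a_n}-\frac{DU(E)}{\sigma\sqrt n}\Big|\to0\quad\text{in probability}.$$
Couple the rescaled walks with $B$ so that they converge uniformly in probability. For every $\varepsilon\in(0,c)$ we then have whp
$$UTV^{c+\varepsilon}[0,1]\le L_n^c\le UTV^{c-\varepsilon}[0,1].$$
The function $c\mapsto UTV^c[0,1]$ is finite and convex on $(0,\infty)$, hence continuous. Letting $\varepsilon\to0$ completes the proof. ∎

## References

Angel, O., Balka, R., Peres, Y., 2017. Increasing subsequences of random walks. Math. Proc. Cambridge Philos. Soc. 163. arXiv:1407.2860.

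Baik, J., Deift, P., Johansson, K., 1999. On the distribution of the length of the longest increasing subsequence of random permutations. J. Amer. Math. Soc. 12, 1119–1178.

Börjes, J., Schawe, H., Hartmann, A. K., 2019. Large deviations of the length of the longest increasing subsequence of random permutations and random walks. Phys. Rev. E 99.

Cox, J. T., Gandolfi, A., Griffin, P. S., Kesten, H., 1993. Greedy lattice animals I: upper bounds. Ann. Appl. Probab. 3.

Ding, J., Wirth, M., 2023. Correlation length of the two-dimensional random field Ising model via greedy lattice animal. Duke Math. J. 172.

Harris, T. E., 1952. First passage and recurrence distributions. Trans. Amer. Math. Soc. 73.

Komlós, J., Major, P., Tusnády, G., 1976. An approximation of partial sums of independent RV's, and the sample DF. II. Z. Wahrsch. Verw. Gebiete 34.

Leighton, T., Shor, P., 1989. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. Combinatorica 9.

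Łochowski, R. M., 2009. Truncated variation, upward truncated variation and downward truncated variation of Brownian motion with drift – their characteristics and applications. arXiv, December 2009.

Logan, B. F., Shepp, L. A., 1977. A variational problem for random Young tableaux. Adv. Math. 26.

Mendonça, J. R. G., 2017. Empirical scaling of the length of the longest increasing subsequences of random walks. J. Phys. A 50, 08LT02.

Mendonça, J. R. G., Freire, M. V., 2026. Longest weakly increasing subsequences of discrete random walks on the integers with heavy tailed distribution of increments. arXiv:2603.29047.

Mendonça, J. R. G., Schawe, H., Hartmann, A. K., 2020. Asymptotic behavior of the length of the longest increasing subsequences of random walks. Phys. Rev. E 101. arXiv:1907.00486.

Otto, F., Palmieri, M., Wagner, C., 2025. On minimizing curves in a Brownian potential. arXiv:2503.12471.

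Talagrand, M., 1995. Concentration of measure and isoperimetric inequalities in product spaces. Publ. Math. IHÉS 81.

Vershik, A. M., Kerov, S. V., 1977. Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux. Dokl. Akad. Nauk SSSR 233.
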